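\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{subsection}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\pf}{\noindent{\bf Proof:} }
\newcommand{\qed}{\hfill$\square$\par\bigskip}
\def\ga{\gamma}
\def\Ga{\Gamma}
\def\D{\partial}

\begin{document}

\title{Orbit equivalence rigidity for nonpositively curved manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that, among compact nonpositively curved manifolds, those of higher rank and the graph manifolds are determined up to affine diffeomorphism by the topology of their geodesic foliations. The time parameter of the flow is not needed. If there is a Euclidean factor and the foliations are $C^2$ equivalent, the second metric may be arbitrary.
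\end{abstract}

\setcounter{section}{1}
\setcounter{subsection}{0}

\subsection{Introduction}

An {\it orbit equivalence} between the geodesic flows of compact Riemannian manifolds $N$ and $N'$ is a homeomorphism $F:S^1N\to S^1N'$ that sends oriented orbits onto oriented orbits. Unlike a conjugacy it may distort time, so it records only the topology of the foliation by geodesics. Every affine (i.e.\ connection preserving) diffeomorphism induces one. Lifted to the universal cover, an affine diffeomorphism is linear on the Euclidean de Rham factor and a homothety on each of the other factors.

In negative curvature the geodesic foliation depends only on the fundamental group \cite{Gr1}. We prove that two basic families of nonpositively curved manifolds lie at the opposite extreme. All manifolds $N,N'$ below are connected, without boundary, and of dimension $n\geq3$.

\begin{theorem}\label{higher}
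Let $N$ and $N'$ be compact and nonpositively curved, with $N$ of rank at least two. Their geodesic flows are orbit equivalent if and only if $N$ and $N'$ are affinely diffeomorphic.
\end{theorem}

\begin{theorem}\label{graphs}
Two compact nonpositively curved graph manifolds have orbit equivalent geodesic flows if and only if they are homothetic.
\end{theorem}

\begin{theorem}\label{any}
Let $N$ be compact and nonpositively curved, and suppose its universal cover has a nontrivial Euclidean factor. Let $N'$ be any compact Riemannian manifold. If some $C^2$ diffeomorphism is an orbit equivalence between their geodesic flows, then $N$ and $N'$ are affinely diffeomorphic.
\end{theorem}

The problem of classifying geodesic foliations in nonpositive curvature grows out of \cite{Gr1} and of Gromov's question \cite{Gr2} whether the action of the fundamental group at infinity is independent of the metric. Croke and Kleiner \cite{C-K1} showed that for graph manifolds it is not, and they classified the boundary actions. This gives necessary conditions for orbit equivalence. These conditions leave many metrics undistinguished: for instance, they do not see a regluing of the Seifert pieces by translations \cite{Cr}. To my knowledge the classification of the foliations themselves has remained open for both families.

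The closest rigidity theorems assume that time is preserved. A $C^0$ conjugacy between nonpositively curved manifolds forces an isometry in higher rank (Croke, Eberlein and Kleiner \cite{C-E-K}) and for graph manifolds (Croke \cite{Cr}). A $C^1$ conjugacy does so, with no curvature assumption at all, when one manifold has a parallel vector field \cite{C-K2}. Our theorems remove the hypothesis on time from the first two results, and from the third when the model is nonpositively curved and the map is $C^2$. For Anosov flows time can be recovered from a different object, the strong unstable foliation (see \cite{Go}).

Our starting point is the method of \cite{Cr}, which has its roots in \cite{C-K2}: the cross section of a product $X\times\R$ is probed by geodesics that are almost vertical. In section \ref{parallel} we see that without time this still gives a map of cross sections that preserves segments. Slightly tilted lines in flat tori then show that this map is affine, and Theorem \ref{higher} follows in section \ref{rank}. In section \ref{graph} we differentiate with respect to the tilt. The height of a geodesic in a Seifert piece is visible to the foliation, and it is the derivative of a renormalized length. Integrating it recovers time. In section \ref{euclid} we prove Theorem \ref{any} by a sequence of moment inequalities which concentrate on the almost vertical vectors.

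I do not treat other manifolds of rank one. Nor do I settle whether the center theorem of \cite{L-Y} holds for all metrics without conjugate points (cf.\ \cite{I-K}, \cite{B-M}). Section \ref{euclid} proves it only for the metrics $N'$ of Theorem \ref{any}.

\subsection{Notation and preliminaries}
\label{defs}

Write $N=M/\Ga$ with $M$ simply connected and nonpositively curved, and let $b:S^1M\to M$ be the base point map. A prime always marks the corresponding object for $N'$. An {\it axis} of $\ga\in\Ga$ is a geodesic that $\ga$ translates forward. The geodesics parallel to a geodesic $\nu$ fill a convex set $M_\nu=X_\nu\times\R$, and we call them {\it vertical}.

For $\xi\in\D M$ let $B_\xi$ be the Busemann function that decreases toward $\xi$ and vanishes at a fixed base point. It is convex, and it depends continuously on $\xi$. If $\zeta$ and $\xi$ are joined by a geodesic we put
$$P(\zeta,\xi)=\min_M\,(B_\zeta+B_\xi).$$
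The minimum is attained at every point of every joining geodesic, since the gradient vanishes there.

We use the following facts about compact nonpositively curved manifolds of dimension at least two (\cite[Chapter III]{Ba}, and \cite{B-B-S} for (a) in higher rank).

\begin{itemize}
\item[(a)] The vectors tangent to axes are dense in $S^1M$.
\item[(b)] In rank one, the geodesic flow of $N$ has a dense orbit, and $\Ga$ acts minimally on $\D M$.
\item[(c)] In rank one, there is a point $\zeta\in\D M$ (an end of a rank one axis) that is joined by a geodesic to every $\xi\neq\zeta$. These geodesics meet a fixed compact set as long as $\xi$ stays in a compact subset of $\D M-\{\zeta\}$.
\end{itemize}

\subsection{Orbit equivalences and the $M_\nu$}
\label{parallel}

Since $n\geq3$, an orbit equivalence $F$ identifies the fundamental groups of $N$ and $N'$. It lifts to a $\Ga$-equivariant, uniformly continuous homeomorphism $\tilde F:S^1M\to S^1M'$. We write $\tilde F(c)$ for the oriented geodesic that corresponds to $c$. Until section \ref{euclid} both manifolds are nonpositively curved.

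By cocompactness, a bound on $d(b(v),b(w))$ gives a bound on $d(b\tilde F(v),b\tilde F(w))$. The same holds for $\tilde F^{-1}$. So asymptotic half geodesics correspond to asymptotic half geodesics, and there is an equivariant bijection $f:\D M\to\D M'$ that sends the ends of $c$ to those of $\tilde F(c)$. Restricting $\tilde F$ to one unit sphere shows that $f$ is a homeomorphism. In particular $\tilde F$ matches the geodesics parallel to $\nu$ with those parallel to $\nu'=\tilde F(\nu)$. This defines a homeomorphism $G_\nu:X_\nu\to X'_{\nu'}$.

The next argument is the one in \cite{Cr}, with the time parameter left out.

\begin{proposition}\label{segments}
$G_\nu$ takes geodesic segments onto geodesic segments.
\end{proposition}

\pf
Let $y$ lie on a segment $[x_0,x_1]$ of $X_\nu$. Let $c_i$ be the segment of $M_\nu$ from $(x_0,0)$ to $(x_1,i)$, and let $\tau_i$ be the corresponding segment in $M'$. The tangent vectors of $c_i$ become uniformly close to vertical as $i\to\infty$. By uniform continuity there are $\epsilon_i\to0$ such that $\tau_i$ passes within $\epsilon_i$ of the vertical line over $G_\nu(y)$, and its ends lie within $\epsilon_i$ of points $p_i,q_i$ over $G_\nu(x_0),G_\nu(x_1)$.

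By convexity of the distance function, $\tau_i$ lies within $\epsilon_i$ of $[p_i,q_i]$, which projects onto $[G_\nu(x_0),G_\nu(x_1)]$. So $G_\nu(y)$ is within $2\epsilon_i$ of this last segment for every $i$, and hence lies on it. The image of $[x_0,x_1]$ is connected, so it is the whole segment.
\qed

Now let $A\cong\Z^r$ be a subgroup of $\Ga$ that acts as a lattice of translations on flats $E\subset M$ and $E'\subset M'$. Choose origins, and let $L:E\to E'$ be the linear map that matches the two actions. Choose an orthonormal basis $e_j$ of $E'$, and regard its vectors as points of $\D M'$. Up to constants, the functions $-B_{e_j}$ are the coordinates of a Lipschitz, $A$-equivariant map $\pi':M'\to E'$ that is the identity on $E'$. Write $(x,\theta)$ for the unit vector of $E$ at $x$ with direction $\theta$.

\begin{lemma}\label{flat}
We have $f(\theta)=L\theta/|L\theta|$. For each $\theta$ there is an $s(\theta)\in E'$ such that, for all $x\in E$,
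$$\pi'\big(b\tilde F(x,\theta)\big)\equiv Lx+s(\theta)\pmod{\R L\theta}.$$
\end{lemma}

\pf
Since $E/A$ is compact, $b\tilde F(x,\theta)$ stays a bounded distance from $Lx$. So the image of a line of direction $\theta$ is parallel to a line of $E'$ of direction $L\theta$. This gives the first claim.

Along the image each $B_{e_j}$ is convex and differs boundedly from an affine function, so it is affine. Hence $\pi'$ takes the image to a line of direction $L\theta$. It follows that
$$Q(x,\theta)=\pi'\big(b\tilde F(x,\theta)\big)-Lx,$$
taken modulo $\R L\theta$, is invariant under $A$ and under $x\mapsto x+t\theta$. If this linear flow is minimal on $E/A$, then $Q(x,\theta)-Q(y,\theta)\in\R L\theta$ for all $x$ and $y$. Such $\theta$ are dense, and the conclusion passes to limits.
\qed

\subsection{Manifolds of higher rank}
\label{rank}

Rank rigidity and Eberlein's structure theorems (see \cite{Ba}, \cite{Eb}) give a finite index subgroup and a splitting
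$$\Ga_0=\Z^k\times\Ga_1\times\dots\times\Ga_m,\qquad M=\R^k\times M_1\times\dots\times M_m.$$
Here $\Z^k$ is a lattice of translations of $\R^k$. The group $\Ga_i$ acts freely and cocompactly on $M_i$, trivially on the other $M_j$, and by translations $\tau_i:\Ga_i\to\R^k$ on $\R^k$. Each $M_i/\Ga_i$ either has rank one and dimension at least two, or is an irreducible locally symmetric space of noncompact type and higher rank.

The center and splitting theorems of \cite{L-Y} give a splitting $M'=\R^k\times M'_1\times\dots\times M'_m$ with an action of the same form. Let $L_0:\R^k\to\R^k$ be the linear map that matches the actions of $\Z^k$.

\bigskip
\noindent{\bf Proof of Theorem \ref{higher}:}
We show for each $i$ that there is a $\Ga_i$-equivariant affine diffeomorphism $g_i:M_i\to M'_i$, and that $\tau'_i=L_0\tau_i$. In the higher rank symmetric case the first statement is the rigidity theorem of Gromov and Eberlein (\cite{B-G-S}, \cite{Eb}). The second holds because $\Ga_i$ has finite abelianization. So let $M_i$ have rank one.

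If $k>0$, let $E_0=\R^k$ and let $\nu$ be a line in it in a lattice direction. If $k=0$ there is another factor $M_j$, and we let $E_0=\nu$ be an axis in $M_j$. Fix a copy of $M_i\times E_0$ in $M$. Then $M_i$ is a convex subset of $X_\nu$, and $M'_i$ is a factor of $X'_{\nu'}$. Define $g_i$ to be the restriction of $G_\nu$ to $M_i$, followed by the projection to $M'_i$.

Let $\sigma\subset M_i$ and $\sigma'\subset M_i'$ be axes of some $\delta\in\Ga_i$, with translation lengths $l$ and $l'$. Apply Lemma \ref{flat} to $E=\sigma\times E_0$, with $\theta$ the direction of $\nu$ and $e_1$ the direction of $\sigma'$. The map $L$ takes the directions of $E_0$ to directions orthogonal to $e_1$, so
$$-B_{e_1}\big(g_i\sigma(t)\big)=(l'/l)\,t+const.$$
By Proposition \ref{segments}, $g_i\sigma$ runs along a geodesic. This geodesic is parallel to $\sigma'$, because $g_i\sigma(t)$ stays a bounded distance from $\sigma'(l't/l)$. Thus $g_i\sigma$ is a geodesic of constant speed $l'/l$.

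By (a) and continuity, $g_i$ takes every geodesic to a constant speed geodesic. The speed is a continuous, flow invariant function on $S^1M_i$. It is $\Ga_i$-invariant on axes, hence everywhere. By (b) it is constant. The two factors have the same dimension (the cohomological dimension of $\Ga_i$), so $g_i$ is a homothety onto $M_i'$.

Each $\delta\in\Ga_i$ moves the subset $M_i$ of $X_\nu$ to a parallel copy of itself. The equivariance of $\tilde F$ therefore shows that the homotheties $g_i\delta$ and $\delta g_i$ are a bounded distance apart. As $M_i$ has no Euclidean factor, they are equal.

Next suppose $k>0$ and put $\chi=\tau'_i-L_0\tau_i$. By Lemma \ref{flat}, the $\R^k$ component of the direction $f(\sigma(\infty))$ is
$$\chi(\delta)\big/\sqrt{|\chi(\delta)|^2+l'^2}.$$
The $\R^k$ component of $f$ is continuous and $\Ga_i$-invariant on $\D M_i$, so it is constant by (b). Replacing $\delta$ by $\delta^{-1}$ changes its sign. Hence $\chi=0$.

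So $L_0\times g_1\times\dots\times g_m$ is an affine diffeomorphism that is equivariant for $\Ga_0$, and hence for a finite index normal subgroup $\Ga_*\subset\Ga_0$ of $\Ga$. Two $\Ga_*$-equivariant affine diffeomorphisms differ by an affine map of $M'$ with bounded displacement. Such a map preserves the speed of every geodesic, so it is an isometry, and therefore a translation of $\R^k$. Thus these diffeomorphisms form an affine space, on which the finite group $\Ga/\Ga_*$ acts affinely by conjugation. The barycenter of an orbit descends to an affine diffeomorphism $N\to N'$. The converse is clear.
\qed

\subsection{Graph manifolds}
\label{graph}

By a graph manifold we mean a nongeometric $3$-manifold whose canonical decomposition has only Seifert pieces. A nonpositively curved metric on it has rank one. We recall its structure from \cite{Sh}, as presented in \cite{Cr} and \cite{C-K1}. For this description we pass to a finite cover in which each piece is the product of a circle and an orientable surface of negative Euler characteristic.

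The space $M$ is a union of convex sets $M_v=X_v\times\R$ indexed by the vertices of a tree. The tree and its stabilizers depend only on the group, so the same tree serves for $M'$. Each $X_v$ is a Gromov hyperbolic surface with geodesic boundary. The stabilizer of $v$ acts on $\R$ by translations, and cocompactly on $X_v$ through a nonabelian free group. Its center translates vertically. Its action on the Cantor set $\D_\infty X_v$ is minimal.

The edges $e$ at $v$ correspond to the boundary lines of $X_v$. No two of these lines share an end, and their ends are dense in $\D_\infty X_v$. If $e$ joins $v$ to $w$, then $M_v\cap M_w=S_e\times\R$, where $S_e$ is the maximal flat strip (possibly of width zero) along that line. On this slab the vertical directions of $v$ and $w$ are not parallel. The stabilizer of $e$ acts as a lattice on each plane of the slab, so we have a linear map $L_e$ as in Lemma \ref{flat}.

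The ideal boundary $\D_\infty M_v$ consists of two poles and the points $(\eta,\phi)$, where $\eta\in\D_\infty X_v$ and $\phi\in(0,\pi)$ is the angle with the upward vertical. The planes of the slab of $e$ have a common circle at infinity $C_e$. These circles meet only at the poles, and their union is dense in $\D_\infty M_v$. Each $C_e$ cuts $\D M$ into two open discs. We call the one containing $\D_\infty M_v-C_e$ the {\it $v$-side} of $C_e$. The complement of the interior of $M_v$ is a disjoint union of closed half spaces, one for each edge at $v$. By Lemma \ref{flat}, $f(C_e)=C'_e$. So $f$ also matches the sets $\D_\infty M_v$ and the sides.

Our first lemma is essentially contained in \cite{C-K1}.

\begin{lemma}\label{slopes}
There are $\lambda_v,\mu_v>0$ such that, for every edge $e$ at $v$, the map $L_e$ preserves the horizontal and vertical directions of $v$ and stretches them by $\lambda_v$ and $\mu_v$ respectively.
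\end{lemma}

\pf
The statement about the vertical comes from the center of the stabilizer. For fixed $\phi$, the angle of $f(\eta,\phi)$ with the vertical is a continuous invariant function of $\eta$, so it is constant. Taking $\phi=\pi/2$ and the two ends of one boundary line shows that $L_e$ preserves the horizontal. Taking $\phi=\pi/4$ shows that the horizontal stretch does not depend on $e$.
\qed

Put
$$\rho_v(\phi)=\frac{\lambda_v^2\mu_v^2}{(\lambda_v^2\sin^2\phi+\mu_v^2\cos^2\phi)^{3/2}}.$$
The next lemma turns topological information into metric information.

\begin{lemma}\label{derivative}
Let $\eta$ be an end of the boundary line of $X_v$ belonging to $e$, and let $\xi_\phi=(\eta,\phi)$ for $\phi$ in an open interval $J\subset(0,\pi)$. Let $\zeta_1,\zeta_2$ lie on the $v$-side of $C_e$. Suppose they are joined to the $\xi_\phi$ by geodesics that meet a fixed compact set as long as $\phi$ stays in a compact subset of $J$. Then
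$$u(\phi)=P(\zeta_1,\xi_\phi)-P(\zeta_2,\xi_\phi),\qquad
u'(\phi)=P'(f\zeta_1,f\xi_\phi)-P'(f\zeta_2,f\xi_\phi)$$
are locally Lipschitz, and $du'/d\phi=\rho_v(\phi)\,du/d\phi$ almost everywhere.
\end{lemma}

\pf
Let $h$ and $-z$ be Busemann functions of $M$ for $(\eta,\pi/2)$ and for the upper pole. On $M_v$, $h$ is a Busemann function of $X_v$ and $z$ is the height. Set
$$U_\phi=h\sin\phi-z\cos\phi,\qquad H_\phi=\D_\phi U_\phi=h\cos\phi+z\sin\phi.$$
On $M_v$, $U_\phi$ is a Busemann function for $\xi_\phi$, and $H_\phi$ is constant along each ray to $\xi_\phi$.

Let $c$ be a geodesic from $\zeta=\zeta_i$ to $\xi_\phi$. It lies in none of the closed half spaces complementary to $M_v$: the one at $e$ is excluded by $\zeta$, and the others by $\xi_\phi$. So $c$ enters the interior of $M_v$, and by convexity it then stays in $M_v$. Write $H(c)$ for the constant value of $H_\phi$ on this tail. Entering the interior is an open condition, so by compactness we can choose points $m_\phi\in M_v$ on the given geodesics that are locally bounded in $\phi$.

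The function $p(\phi)=\min_{M_v}(B_\zeta+U_\phi)$ differs from $P(\zeta,\xi_\phi)$ by a term independent of $\zeta$. The minimum is attained at $m_\phi$, so
$$p(\psi)-p(\phi)\leq U_\psi(m_\phi)-U_\phi(m_\phi).$$
Hence $p$ is locally Lipschitz, and wherever it is differentiable
\begin{equation}\label{envelope}
\frac{dp}{d\phi}=H_\phi(m_\phi)=H(c).
\end{equation}
All of this applies to the image geodesics too, since $\tilde F$ preserves compactness and $f$ preserves sides.

It remains to compare $H(c)$ with $H'(\tilde F(c))$. Let $\sigma$ be the inner edge of the strip $S_e$, and put $E=\sigma\times\R$. The tail of $c$ projects to a ray in $X_v$ ending at $\eta$. This ray misses $S_e$, since otherwise $c$ would lie in the slab and $\zeta$ on $C_e$. Its distance to $\sigma$ is convex and bounded, so it has a limit. If the limit were positive, translates of the ray along $\sigma$ would subconverge to a line parallel to $\sigma$ outside $S_e$. The flat strip theorem would then contradict the maximality of $S_e$.

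So there is a line $c_0$ in $E$, of direction $\theta=(\sin\phi,\cos\phi)$, with $d(\dot c(t),\dot c_0(t))\to0$. Then $H(c)=H(c_0)$. By uniform continuity $\tilde F(\dot c(t))$ and $\tilde F(\dot c_0(t))$ also approach each other. Let $\phi'$ be the angle of $L_e\theta$ with the vertical. Up to constants, $H_\phi=\det(\theta,\cdot)$ on $E$, and $H'_{\phi'}=\det(L_e\theta,\pi')/|L_e\theta|$ on $M'$, where $\pi'=(-h',z')$. Lemma \ref{flat} applied to $c_0$ now gives
$$H'(\tilde F(c))=\frac{\lambda_v\mu_v}{|L_e\theta|}\,H(c)+s_0(\phi),$$
with $s_0$ independent of $\zeta$. Subtract these equations for $\zeta_1$ and $\zeta_2$, and use (\ref{envelope}) together with $d\phi'/d\phi=\lambda_v\mu_v/|L_e\theta|^2$.
\qed

\begin{lemma}\label{conformal}
All the numbers $\lambda_v$ and $\mu_v$ are equal.
\end{lemma}

\pf
Adjacent vertices share a map $L_e$, so it is enough to show that $\lambda_v=\mu_v$ for each $v$. Suppose not, and let $e$ join $v$ to $w$. By Lemma \ref{slopes} both vertical directions are eigendirections of $L_e^*L_e$, which is not scalar. So they are orthogonal, $\lambda_w=\mu_v$ and $\mu_w=\lambda_v$. Hence $\rho_w(\psi)=\rho_v(\pi/2-\psi)$. Since $\rho_v$ is strictly monotone on $[0,\pi/2]$, we have $\rho_v(\phi)\neq\rho_w(\psi)$ on the triangle
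$$T=\{(\phi,\psi):\ \phi<\pi/2,\ \psi<\pi/2,\ \phi+\psi>\pi/2\}.$$

Choose ends $\eta_1$ and $\eta_2$ of boundary lines of $X_v$ and $X_w$ that belong to edges other than $e$. Put $\zeta_\phi=(\eta_1,\phi)\in\D_\infty M_v$ and $\xi_\psi=(\eta_2,\psi)\in\D_\infty M_w$. On a plane $\Pi$ of the slab of $e$, the two heights $z_v,z_w$ are orthonormal coordinates. On $\Pi$ the sum of the Busemann functions $U_\phi$ and $U_\psi$ of these points is
\begin{equation}\label{wall}
\big(\beta_1(z_w)\sin\phi-z_w\cos\psi\big)+\big(\beta_2(z_v)\sin\psi-z_v\cos\phi\big).
\end{equation}
Here $\beta_i$ is a Busemann function of $\eta_i$, restricted to a line that does not end at $\eta_i$. So $\beta_i$ is convex and $|\dot\beta_i|<1$. By Gromov hyperbolicity $\dot\beta_i\to\pm1$ at $\pm\infty$.

For $(\phi,\psi)\in T$, the function (\ref{wall}) therefore attains a minimum $p(\phi,\psi)$. The minimum points are locally bounded in $(\phi,\psi)$ and satisfy
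\begin{equation}\label{snell}
\dot\beta_1(z_w)=\frac{\cos\psi}{\sin\phi},\qquad\dot\beta_2(z_v)=\frac{\cos\phi}{\sin\psi}.
\end{equation}
At such a point the unit vectors toward $\zeta_\phi$ and $\xi_\psi$ have opposite components along $\Pi$, and they point to opposite sides of $\Pi$. So they are opposite, and the point lies on a geodesic from $\zeta_\phi$ to $\xi_\psi$. In particular $p$ equals $P(\zeta_\phi,\xi_\psi)$ up to a function of $\phi$ plus a function of $\psi$.

Lemma \ref{derivative} now applies in each variable. The function $p'(\phi,\psi)=P'(f\zeta_\phi,f\xi_\psi)$ is continuous, and as distributions on $T$
$$\rho_v(\phi)\,\D_\phi\D_\psi p=\D_\phi\D_\psi p'=\rho_w(\psi)\,\D_\phi\D_\psi p.$$
Hence $\D_\phi\D_\psi p=0$, and $p$ is a function of $\phi$ plus a function of $\psi$. Fix a $\psi$ at which the second function is differentiable. By (\ref{envelope}) the number
$$\D_\psi p=\beta_2(z_v)\cos\psi+z_w\sin\psi$$
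does not depend on $\phi$. But as $\phi$ decreases to $\pi/2-\psi$, both right hand sides in (\ref{snell}) tend to $1$. So $z_v$ and $z_w$ tend to $+\infty$, and so does this number. This is a contradiction.
\qed

\noindent{\bf Proof of Theorem \ref{graphs}:}
By Lemma \ref{conformal} we may rescale $N'$ so that every $\rho_v$ is $1$. From here on $\Ga$ is the full fundamental group. Let $Z$ be the $\Ga$-orbit of a point as in (c). It misses every $\D_\infty M_v$, because a point of such a set has other points at Tits distance less than $\pi$, and no geodesic joins it to them. For $\zeta\in Z$ and $\xi\neq\zeta$ put
$$\Delta(\zeta,\xi)=P'(f\zeta,f\xi)-P(\zeta,\xi).$$
By (c) and the continuity of $\tilde F$, this is continuous in $\xi$.

Fix $\zeta_1,\zeta_2\in Z$. We claim that $\Delta(\zeta_1,\cdot)-\Delta(\zeta_2,\cdot)$ is constant. For all but at most two edges $e$ at $v$, both points lie on the $v$-side of $C_e$. By Lemma \ref{derivative} the function is constant on each such $C_e$. These circles share the poles and have dense union in $\D_\infty M_v$, so it is constant on $\D_\infty M_v$. Adjacent vertices share a circle, so the constant does not depend on $v$. The union of the sets $\D_\infty M_v$ is dense by (b), and the claim follows.

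The rest is the usual passage from cross ratios to a conjugacy (cf.\ \cite{O}). By the claim, $\Delta(\zeta,\xi)=a(\xi)+k(\zeta)$ with $a$ continuous on all of $\D M$. Since $\Delta$ is symmetric on $Z$, the function $k-a$ is constant there, and we can arrange that $k=a$.

For $\ga\in\Ga$ define the numbers
$$\kappa(\ga,\xi)=(B'_{\ga f\xi}\circ\ga-B'_{f\xi})-(B_{\ga\xi}\circ\ga-B_\xi).$$
Then $\Delta(\ga\zeta,\ga\xi)=\Delta(\zeta,\xi)+\kappa(\ga,\zeta)+\kappa(\ga,\xi)$. So $\chi(\xi)=a(\ga\xi)-a(\xi)-\kappa(\ga,\xi)$ satisfies $\chi(\zeta)+\chi(\xi)=0$ whenever $\zeta\in Z$ and $\xi\neq\zeta$. As $Z$ has at least three points, $\chi=0$.

Given a geodesic $c$ ending at $\xi$, send $\dot c(0)$ to the unit tangent vector of $\tilde F(c)$ at the unique point $x'$ with
$$B'_{f\xi}(x')=B_\xi(c(0))+a(\xi).$$
This is a homeomorphism $S^1M\to S^1M'$ that preserves time. It is $\Ga$-equivariant because $\chi=0$. So $N$ and the rescaled $N'$ have $C^0$ conjugate geodesic flows. By the main theorem of \cite{Cr}, compact nonpositively curved graph manifolds with $C^0$ conjugate geodesic flows are isometric. The converse is clear.
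\qed

\subsection{Manifolds with a Euclidean factor}
\label{euclid}

In this section $N'$ is arbitrary and $F$ is a $C^2$ diffeomorphism. By Theorem \ref{higher} we only need to show that $N'$ is nonpositively curved, so we may pass to finite covers and rescale. We can then assume that $M=X\times\R$, that $\Ga$ acts on $\R$ by translations, and that the unit vertical translation is a central element $\ga\in\Ga$. Vertical translation gives an action $R_s$ of $\R/\Z$ on $S^1N$ that commutes with the geodesic flow $g_t$. Let $W$ be its generator.

If $\delta\in\Ga$ has an axis $\sigma$ in $X$, we call $E=\sigma\times\R$ a {\it periodic plane}. The group $A=\langle\delta,\ga\rangle$ acts on it as a lattice. By (a), the vectors tangent to periodic planes are dense.

\begin{lemma}\label{noconj}
$N'$ has no conjugate points. After rescaling, it carries a unit vector field $V$, tangent to the axes of $\ga$, whose dual form $\omega$ is closed and has period $1$ on $\ga$.
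\end{lemma}

\pf
Any two axes in $M$ of an element $\alpha\in\Ga$ bound a flat strip of axes. By the first variation formula, all axes of $\alpha$ in $M'$ therefore have the same period. One of them realizes the minimal displacement $l'(\alpha)$, so all do. Applying this to the powers of $\alpha$ shows that every axis in $M'$ is minimizing. Axes are dense by (a), so every geodesic in $M'$ is minimizing.

The rest is from \cite{C-S} (see also \cite{I-K}). The displacement function of $\ga$ is smooth and descends to $N'$, and its critical points lie on axes. Hence it is constant, say equal to $1$, and the axes are the flow lines of $V(x)=\exp_x^{-1}(\ga x)$. The Busemann function of one axis is $1$-Lipschitz and drops by $1$ under $\ga$. So it decreases at unit rate along every axis, and its gradient is $-V$.
\qed

We use $F$ to pull back to $S^1N$ both $\omega$ and the Liouville $1$-form $\vartheta$ of $S^1N'$. The kernel of $\Omega=d\vartheta$ is the direction of $g_t$, so $\Omega$ is $g_t$-invariant. A bar will denote the average over $R_s$.

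\begin{lemma}\label{action}
The form $\Omega$ is $R_s$-invariant. The function $I=\bar\vartheta(W)$ is $g_t$-invariant and satisfies $i_W\Omega=-dI$ and $|I|\leq1$.
\end{lemma}

\pf
Consider the Fourier components $\Omega_k=\int_0^1e^{-2\pi iks}R_s^*\Omega\,ds$. Let $v$ be tangent to a periodic plane, at angle $\phi\in(0,\pi)$ to the vertical. Suppose $\delta$ translates the plane by $l$ horizontally and by $\tau$ vertically. Then $R_{-s}g_t$ fixes $v$ when $t=l/\sin\phi$ and $s=l\cot\phi-\tau$, and it multiplies $\Omega_k$ by $e^{-2\pi iks}$. The eigenvalues of its derivative at $v$ are $1$ and those of the Poincar\'e map of $\sigma$, so they do not depend on $\phi$.

If $\Omega_k(v)\neq0$, then $e^{-2\pi iks}$ is a product of two of these eigenvalues. For $k\neq0$ this happens for only countably many $\phi$. By density $\Omega_k=0$, so $\Omega$ is invariant. Thus $d\bar\vartheta=\Omega$, and Cartan's formula gives $i_W\Omega=-dI$. In particular $I$ is $g_t$-invariant.

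For the bound, fix a periodic plane $E$. For a unit vector $\theta$, let $\Lambda_\theta\in E^*$ be the average over $E/A$ of the restriction of $\vartheta$ to $E\times\{\theta\}$. Since the flow direction lies in the kernel of $d\vartheta$, averaging gives $(\D_\theta\Lambda_\theta)(\theta)=0$. Hence the homogeneous function $q(x)=\Lambda_{x/|x|}(x)$ has differential $\Lambda_\theta$ at $\theta$.

The integral of $\vartheta$ along an orbit segment is its length in $N'$, so $q=l'$ on $A$. Since axes minimize, $l'(\alpha)=\lim d(x,\alpha^jx)/j$, and this is subadditive on the abelian group $A$. So $q$ is convex, and $\Lambda_\theta(\pm\ga)\leq q(\pm\ga)=1$. If $\theta$ is not vertical, $I$ is constant on $E\times\{\theta\}$ and equal to $\Lambda_\theta(\ga)$. The bound follows by density.
\qed

The next proof starts from an identity of Duistermaat--Heckman type \cite{D-H}. The idea of averaging a unit closed form over the Liouville measure is borrowed from Burago and Ivanov \cite{B-I}.

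\begin{proposition}\label{split}
$V$ is parallel.
\end{proposition}

\pf
We have $\bar\omega(W)=1$. The form $\bar\omega\wedge\bar\vartheta\wedge\Omega^{n-1}$ vanishes, since its degree exceeds the dimension of $S^1N$. Contracting it with $W$ gives
$$\bar\vartheta\wedge\Omega^{n-1}=I\,\bar\omega\wedge\Omega^{n-1}+(n-1)\,\bar\omega\wedge\bar\vartheta\wedge dI\wedge\Omega^{n-2}.$$
Multiply by $I^{2k-2}$, where $k\geq1$, and apply Stokes' theorem to the last term:
$$\int I^{2k-2}\,\bar\vartheta\wedge\Omega^{n-1}=\frac{n+2k-2}{2k-1}\int I^{2k-1}\,\bar\omega\wedge\Omega^{n-1}.$$
The forms $\vartheta-\bar\vartheta$ and $\omega-\bar\omega$ are closed and have average zero, so they are exact. The forms $I^j\Omega^{n-1}$ are closed. So we may drop the bars.

Let $K(v)=\langle V,v\rangle$, and let $\mathbb E$ be the mean for the Liouville measure of $S^1N'$. Since $\omega\wedge\Omega^{n-1}=K\,\vartheta\wedge\Omega^{n-1}$, we get
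$$\mathbb E(I^{2k-1}K)=\frac{2k-1}{n+2k-2}\,\mathbb E(I^{2k-2}).$$
On each unit sphere $K$ is a coordinate function, so
$$m_k=\mathbb E(K^{2k})=\prod_{j=1}^k\frac{2j-1}{n+2j-2}\ \geq\ const\cdot k^{-(n-1)/2}.$$
Put $r_k=\mathbb E(I^{2k})/m_k$, so that $r_0=1$. The identity now reads $\mathbb E(I^{2k-1}K)=r_{k-1}m_k$. H\"older's inequality gives
$$r_{k-1}\leq r_k^{(2k-1)/2k}.$$
If $r_1>1$, it follows that
$$\log r_k\ \geq\ \log r_1\prod_{j=2}^k\frac{2j}{2j-1}\ \geq\ \sqrt{\frac{k+1}2}\,\log r_1.$$
But $|I|\leq1$, so $\log r_k\leq-\log m_k=O(\log k)$. Hence $r_1\leq1$, and
$$\mathbb E\big((I-K)^2\big)=(r_1-1)\,m_1\leq0.$$
So $K=I$ is constant along geodesics, which means that $V$ is a Killing field. Its dual form is closed, so it is parallel.
\qed

\noindent{\bf Proof of Theorem \ref{any}:}
By Proposition \ref{split}, $M'=X'\times\R$, where $X'$ has no conjugate points. The axes of $\ga$ correspond under $\tilde F$, which gives an equivariant $C^2$ homeomorphism $G:X\to X'$. Proposition \ref{segments} holds for $G$: the segments $\tau_i$ in its proof project to geodesic segments of $X'$, and these depend continuously on their ends. So $G$ takes an axis $\sigma$ of $\delta$ onto an axis $\sigma'$ of $\delta$.

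Let $B$ be the Busemann function of $\sigma'$ in $X'$, let $z'$ be the height, and put $\pi'=(-B,z')$. As in Lemma \ref{noconj}, $B$ is affine along every axis of every nonzero power of $\delta$. So if $\theta$ is a lattice direction of $E=\sigma\times\R$, then $\pi'$ takes the images of the lines of direction $\theta$ into lines of direction $L\theta$. By continuity this holds for all $\theta$. That is the only geometric input to the congruence in Lemma \ref{flat}, which therefore holds here too. For vertical $\theta$ it says that $G\sigma$ has constant speed.

Axes are dense, so $G$ takes every geodesic to a constant speed geodesic and is an affine diffeomorphism. Thus $X'$ is obtained from $X$ by rescaling de Rham factors and changing the flat metric on the Euclidean factor. In particular $N'$ is nonpositively curved, and Theorem \ref{higher} applies.
\qed

\end{document}
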